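\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\fe}{\mathfrak{e}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}

\begin{document}

\title{On the failure of the inviscid limit for the compressible Navier-Stokes system with impermeable walls}
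\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we prove that the inviscid limit can fail for the three-dimensional compressible Navier-Stokes system with constant viscosity coefficients, no external force and a smooth fixed wall. The pressure is $\rho^\gamma$ with $1<\gamma<17/16$, and the solutions are finite energy weak solutions which satisfy the energy equality.

We first consider the no-slip condition in an arbitrary smooth bounded domain. Every smooth Euler flow which initially slips on the boundary has viscous approximations which converge in the energy space at time zero and separate from it at once.

We then consider a flat channel, with the no-slip condition or with the Navier condition for any fixed positive friction. There the solutions can be taken smooth near the walls, with a skin friction and a dissipation in Kato's layer which do not depend on the viscosity.

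Both results rest on a convex integration scheme which operates inside the energy class. It also shows that, for these exponents, finite energy weak solutions are not unique and that their limits need not be solutions.
\end{abstract}

\section{Introduction}

Let a viscous fluid adhere to a smooth wall, and let its initial state converge in the energy space to that of a smooth Euler flow as the viscosity vanishes. A classical question is whether the convergence persists at positive times. Kato \cite{Kato} showed that, for an incompressible fluid, it does exactly when the dissipation vanishes in a strip whose width is of the order of the viscosity. Sueur \cite{Sueur} obtained a sufficient condition of this kind for compressible fluids. He also proved convergence under the Navier condition when the friction tends to zero, and he singled out the case of a friction of order one as open.

\medskip\noindent
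These criteria have since been refined and carried over to other models, see \cite{BN,WZ,SW,LTT}. Unconditional results for the no-slip condition require analyticity, symmetry or some special structure of the boundary layer, see the survey \cite{MM}. In the incompressible case Vasseur and Yang \cite{VY} proved that the separation from a uniform stream grows at most linearly in time. As far as we know, no example was available in which the limit fails for an unforced Navier-Stokes system with constant viscosity, a smooth fixed wall and a smooth Euler flow.

\medskip\noindent
We give such examples for the compressible system. They are weak solutions in the sense used in \cite{Sueur}, and they even satisfy the energy equality. Their scope is limited in two ways. The adiabatic exponent must lie in $(1,17/16)$, whereas the existence theory of Lions \cite{Lions} and of Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} covers $\gamma>3/2$. Moreover the initial data, which depend on the viscosity, are not smooth. We do not decide the question for $\gamma>3/2$, nor for incompressible fluids.

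\medskip\noindent
Let us describe the method. We relax the system by adding a positive Reynolds stress, and we build relaxed solutions in which this stress carries momentum to the wall. Similar turbulent zones were used for the Euler equations by Bardos, Sz\'ekelyhidi and Wiedemann \cite{BSW} and by Chiodaroli, De Lellis and Kreml \cite{CDK}. We then remove the stress by convex integration, in the spirit of De Lellis and Sz\'ekelyhidi \cite{DLS}.

The second step is the main one. The schemes available for viscous fluids, such as those of Buckmaster and Vicol \cite{BV} and of Li, Qu, Zeng and Zhang \cite{LQZZ}, do not give a velocity in $L^2_tH^1_x$. We let the stress be carried by small, dense and fast balls of gas, which we call pellets. A pellet of radius $r$, mass $m$ and speed $V$ has kinetic energy about $mV^2$ and dissipates at a rate about $rV^2$, which is negligible if $r\ll m$. The difficulty is that its own pressure must be balanced by a \emph{positive} stress. The estimates for positive divergence free tensors \cite{Serre} indicate that this cannot be done statically, and steady flows do satisfy good a priori bounds for all $\gamma>1$, see \cite{PW}. We use instead the inertia of the surrounding gas, through which the pellet sweeps very quickly. This is a form of the temporal corrector of \cite{BV}. Concentrated densities, and moving blobs which are averaged in time, appear in the work on the transport equation of Modena and Sz\'ekelyhidi \cite{MS} and of Bru\`e, Colombo and Kumar \cite{BCK}.

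\subsection{The compressible Navier-Stokes system}

The unknowns are the density $\rho$ and the velocity $u$. They satisfy
\begin{gather}
\label{NS1}
\partial_t\rho+\div(\rho u)=0,\\
\label{NS2}
\partial_t(\rho u)+\div(\rho u\otimes u)+\nabla p(\rho)=\eps\div\bS(\nabla u),
\end{gather}
where $\eps>0$, $p(\rho)=\rho^\gamma$ and
\[
\bS(\nabla u)=\mu\Big(\nabla u+(\nabla u)^T-\frac23(\div u)\Id\Big)+\eta(\div u)\Id,
\]
with constants $\mu>0$ and $\eta\geq0$. The domain $\Omega$ is either a smooth bounded domain of $\R^3$ or the channel $(\R/\mathbb Z)^2\times(0,1)$. We denote by $n$ its outward normal, and we set
\[
d(x)=\dist(x,\partial\Omega),\qquad \Gamma_h=\{x\in\Omega:\ d(x)<h\},\qquad
\E(\rho,u)=\int_\Omega\Big(\frac12\rho|u|^2+\frac{\rho^\gamma}{\gamma-1}\Big)dx .
\]
By an \emph{Euler flow} we mean a smooth solution $(\rho^E,u^E)$ of \eqref{NS1}--\eqref{NS2} with $\eps=0$, on some $[0,T_0]\times\overline\Omega$, such that $\rho^E>0$ and $u^E\cdot n=0$ on $\partial\Omega$. As in \cite{Sueur}, the distance to it is measured by
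\[
\mathcal D_\eps(t)=\|\rho-\rho^E\|_{L^\gamma(\Omega)}(t)+\int_\Omega\rho|u-u^E|^2(t)\,dx .
\]

\subsection{No-slip conditions}

We first require that $u=0$ on $\partial\Omega$.

\begin{Definition}
\label{DefWeak}
A pair $(\rho,u)$ with $\rho\geq0$ is a finite energy weak solution on $[0,T]$ if the following properties hold.
\begin{itemize}
\item The functions $\rho$, $\rho u$, $\rho|u|^2$ are weakly continuous in time with values in $L^\gamma$, $L^{\frac{2\gamma}{\gamma+1}}$, $L^1$ respectively, and $u\in L^2(0,T;H^1_0(\Omega))$.
\item Equation \eqref{NS1} holds against test functions in $C^\infty([0,T]\times\overline\Omega)$, and \eqref{NS2} holds against test functions in $C_c^\infty([0,T]\times\Omega)$.
\item For almost every $t$,
\begin{equation}
\label{energy}
\E(\rho,u)(t)+\eps\int_0^t\!\!\int_\Omega\bS(\nabla u):\nabla u\,dx\,dt'\leq\E(\rho,u)(0).
\end{equation}
\end{itemize}
We call it \emph{conservative} if in addition $\inf\rho>0$,
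\[
\rho\in C([0,T];L^\gamma),\qquad u\in C([0,T];H^1),\qquad\sqrt\rho\,u\in C([0,T];L^2),
\]
equation \eqref{NS1} holds in the renormalized sense, and \eqref{energy} is an equality for every $t$.
\end{Definition}

The compressible version of Kato's theorem reads as follows.

\begin{Theorem}[\cite{Sueur}]
\label{ThSueur}
Let $\gamma>3/2$ and $c>0$. Consider an Euler flow in a smooth bounded domain, and finite energy weak solutions such that $\mathcal D_\eps(0)\to0$ and
\begin{equation}
\label{Kato}
\eps\int_0^T\!\!\int_{\Gamma_{c\eps}}\Big(\frac{\rho|u|^2}{d^2}+\frac{\rho^2(u\cdot n)^2}{d^2}+|\nabla u|^2\Big)dx\,dt\to0
\end{equation}
as $\eps\to0$. Then $\sup_{(0,T)}\mathcal D_\eps\to0$.
\end{Theorem}

The lower bound on $\gamma$ serves there to guarantee that solutions exist. The proof, which rests on the relative energy inequality of \cite{FJN}, only uses $\gamma>1$. Our first result shows that hypothesis \eqref{Kato} cannot be dropped in general.

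\begin{Theorem}
\label{ThDomain}
Let $1<\gamma<17/16$ and let $\Omega\subset\R^3$ be a smooth bounded domain. Consider an Euler flow such that $u^E(0,\cdot)$ is not identically zero on $\partial\Omega$. Then there are $T,c>0$ and, for every small $\eps>0$, a conservative solution on $[0,T]$ such that, as $\eps\to0$,
\[
\mathcal D_\eps(0)\to0,\qquad\eps\int_0^T\!\!\int_\Omega|\nabla u|^2\,dx\,dt\to0,
\]
and nevertheless
\begin{equation}
\label{separation}
\liminf_{\eps\to0}\int_\Omega\rho|u-u^E|^2(t)\,dx\geq ct\qquad\text{for all }t\in[0,T].
\end{equation}
\end{Theorem}

Thus Kato's original condition, which is the last term of \eqref{Kato} alone, does not imply convergence for these exponents. Some slip is necessary for such a result: if $u^E$ vanishes on the boundary at all times, the argument of \cite{Sueur} needs no corrector and gives convergence unconditionally.

\subsection{Navier conditions}

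We now allow the condition
\begin{equation}
\label{Navier}
u\cdot n=0,\qquad\eps(\bS(\nabla u)n)_{tan}+\beta u_{tan}=0\qquad\text{on }\partial\Omega,
\end{equation}
with a friction $\beta>0$. Definition \ref{DefWeak} is modified in the usual way. The velocity is only tangent to the boundary, and so are the test functions $\phi$ in \eqref{NS2}. The weak formulation contains the friction term $\beta\int_{\partial\Omega}u\cdot\phi$, and $\beta\int_0^t\int_{\partial\Omega}|u|^2$ is added to the left hand side of \eqref{energy}. We let $\beta=\infty$ stand for the no-slip condition, in which case these boundary terms are omitted.

The solutions of Theorem \ref{ThDomain} are rough up to the boundary, and they pass momentum to it through the convective term. The next result shows that the failure does not depend on this feature.

\begin{Theorem}
\label{ThChannel}
Let $1<\gamma<17/16$, $\beta\in(0,\infty]$ and $A>0$. Let $\Omega$ be the channel and $(\rho^E,u^E)=(1,Ae_1)$. There are $T,\tau,c,c_0>0$ and, for every small $\eps>0$, a conservative solution on $[0,T]$ with the following properties.
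\begin{itemize}
\item In $[0,T]\times\Gamma_{c_0\eps}$ the density is constant and the velocity is the Couette flow
\[
u=\Big(\frac\tau\beta+\frac{\tau d}{\mu\eps}\Big)e_1 .
\]
\item As $\eps\to0$ we have $\mathcal D_\eps(0)\to0$, while \eqref{separation} holds and
\[
\int_\Omega\rho u\cdot e_1(t)\,dx\to A-2\tau t\qquad\text{for all }t\in[0,T].
\]
\end{itemize}
\end{Theorem}

The skin friction is equal to $\tau$, and
\[
\eps\int_0^T\!\!\int_{\Gamma_{c_0\eps}}|\nabla u|^2\,dx\,dt=\frac{2c_0\tau^2T}{\mu^2}
\]
for every small $\eps$. The momentum does not converge to that of the Euler flow, even weakly. The case $\beta<\infty$ shows that, for these exponents, the assumption $\beta\to0$ made in \cite{Sueur} cannot be replaced by $\beta=O(1)$.

\subsection{Subsolutions}

Both theorems follow from a flexibility result at fixed viscosity. We fix an open set $\cO\subset\Omega$ and a nonnegative divergence free matrix field $D$, in one of two ways.
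\begin{itemize}
\item[(a)] $\cO=\Omega$, $D=\Id$ and $\beta=\infty$.
\item[(b)] $\Omega$ is the channel, $\cO=\{d>d_0\}$ with $0<d_0<1/4$, and $D=D_0(x_3)\,e_2\otimes e_2$, where $D_0\in C_c^\infty(1/4,3/4)$ is nonnegative and nonzero.
\end{itemize}

\begin{Definition}
\label{DefSub}
A subsolution is a triple $(\rho,u,R)$, smooth on $[0,T]\times\overline\Omega$, with the following properties.
\begin{itemize}
\item The density is positive, and \eqref{NS1} and the boundary conditions hold.
\item The matrix $R$ is symmetric, positive definite on $\cO\cup\supp D$, and zero on $\Omega\setminus\cO$. It satisfies
\[
\partial_t(\rho u)+\div(\rho u\otimes u+R)+\nabla p(\rho)=\eps\div\bS(\nabla u).
\]
\item The following quantity does not depend on $t$:
\[
\fe=\E(\rho,u)(t)+\frac12\int_\Omega\tr R(t)+\eps\int_0^t\!\!\int_\Omega\bS(\nabla u):\nabla u+\beta\int_0^t\!\!\int_{\partial\Omega}|u|^2 .
\]
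\end{itemize}
\end{Definition}

These are smooth and strict versions of the dissipative solutions of \cite{AFN}. The field $D$ is only used to adjust $\fe$, since adding $c(t)D$ to $R$ does not affect the equations.

\begin{Theorem}
\label{ThFlex}
Let $1<\gamma<17/16$ and $\eps,\delta>0$, and let $(\bar\rho,\bar u,\bar R)$ be a subsolution. Then there is a conservative solution $(\rho,u)$ which is equal to $(\bar\rho,\bar u)$ outside $\cO$ and satisfies $\E(\rho,u)(0)=\fe$ and
\begin{equation}
\label{close}
\sup_{[0,T]}\Big(\|\rho-\bar\rho\|_{L^\gamma}+\|\rho u-\bar\rho\bar u\|_{L^1}+\|u-\bar u\|_{H^1}\Big)\leq\delta .
\end{equation}
\end{Theorem}

The energy equality and \eqref{close} show that $\int\rho|u|^2$ is close to $\int(\bar\rho|\bar u|^2+\tr\bar R)$. Expanding the square, we get for every smooth $U$
\begin{equation}
\label{transfer}
\int_\Omega\rho|u-U|^2\,dx\to\int_\Omega\big(\bar\rho|\bar u-U|^2+\tr\bar R\big)dx\qquad\text{as }\delta\to0,
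\end{equation}
uniformly in time.

For $\gamma>3/2$, limits of solutions with bounded energy and strongly convergent initial densities are solutions. This is the core of the existence theory \cite{Lions,FNP}. The next statement shows that it does not extend to all $\gamma>1$.

\begin{Corollary}
\label{Cor}
Let $1<\gamma<17/16$ and $\eps,T>0$, and consider the no-slip condition in a smooth bounded domain.
\begin{itemize}
\item[(i)] There is a sequence of conservative solutions with bounded energy which converges in $C([0,T];L^\gamma\times H^1)$ to a smooth pair that does not solve \eqref{NS2}.
\item[(ii)] There are two distinct conservative solutions with the same initial data.
\end{itemize}
\end{Corollary}

We do not claim that $17/16$ is optimal. The proofs only use that $p$ is smooth on $(0,\infty)$, that $p'>0$, and that $p(\rho)=O(\rho^\gamma)$ at infinity, the potential energy being in general $\rho\int_1^\rho p(z)z^{-2}dz$. In particular they apply to the isothermal law.

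\section{Proof of Theorem \ref{ThDomain}}

In this section and in the next one we admit Theorem \ref{ThFlex} and we construct subsolutions. We write $q=\rho u$ and
\[
\Pi(\rho,q)=\frac{q\otimes q}\rho+p(\rho)\Id,\qquad E(\rho,q)=\frac{|q|^2}{2\rho}+\frac{\rho^\gamma}{\gamma-1}.
\]
Near the boundary $N=\nabla d$ is the inward normal.

\subsection{A self-similar layer}

We look for a one-dimensional profile, in the variable $\xi=d/t$, which gives momentum to the wall and thereby releases more energy than its Reynolds stress costs. For $y\in\partial\Omega$ let $\rho_*=\rho^E(0,y)$ and $b=u^E(0,y)$, so that $b\cdot N=0$. Primes denote derivatives in $\xi$.

\begin{Proposition}
\label{PropLayer}
Assume that $b\not\equiv0$. There are $K,\xi_*>0$ such that the following holds for all small $\kappa>0$. There are a vector $a(y,\xi)$ and a symmetric matrix $\sR(y,\xi)$, smooth on $\partial\Omega\times[0,\infty)$, of size $O(\kappa)$ in $C^1$ and zero for $\xi\geq\xi_*$, which satisfy the properties below with
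\[
\varrho=\rho_*-a'\cdot N,\qquad\sq=\rho_*b+a-\xi a' .
\]
\begin{itemize}
\item[(i)] The matrix $\sR$ is positive definite for $\xi<\xi_*$, and
\begin{equation}
\label{profile}
\xi^2a''+\big((\Pi(\varrho,\sq)+\sR)N\big)'=0 .
\end{equation}
\item[(ii)] Near $\xi=0$ the functions $\varrho,\sq,\sR$ do not depend on $\xi$, and there $\sq\cdot N=0$ and $(\sR N)_{tan}=-\kappa Kb$. Moreover $\int_0^\infty(\sq-\rho_*b)_{tan}\,d\xi=-\kappa Kb$.
\item[(iii)] We have
\[
\Lambda:=\int_{\partial\Omega}\int_0^\infty\Big(E(\rho_*,\rho_*b)-E(\varrho,\sq)-\frac12\tr\sR\Big)d\xi\,dy\geq\frac{\kappa K}2\int_{\partial\Omega}|b|^2\,dy .
\]
\end{itemize}
\end{Proposition}

\begin{proof}
The sound speed $c_*=p'(\rho_*)^{1/2}$ lies in some interval $[c_-,c_+]$ with $c_->0$. Let $\xi_*=3c_+$ and $K>4/c_-$. In this proof $c$ and $C$ denote positive constants which do not depend on $K$ or $\kappa$.

Choose smooth functions $\phi_1,\phi_2\geq0$ with $\int\xi\phi_1=\int\xi\phi_2=1$, such that $\phi_1$ is supported in $(1/K,2/K)$ and $\{\phi_2>0\}=(2c_+,\xi_*)$. Define $\alpha$ by $\alpha''=\phi_2-\phi_1$ and $\alpha=0$ for $\xi\geq\xi_*$. Then $\alpha(0)=\int\xi\alpha''=0$, so that $\alpha$ is linear on $[0,1/K]$. The function $g(\xi)=\int_\xi^\infty(\phi_1+\phi_2)$ is positive on $[0,\xi_*)$ and satisfies
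\[
\int_0^\infty g=2,\qquad g\geq\frac K2\ \text{ on }[0,1/K],\qquad|\alpha'|+|\alpha-\xi\alpha'|\leq Cg .
\]
Let $\psi(\xi)=K\psi_0(K\xi)$, where $\psi_0\in C_c^\infty([0,1))$ is constant near $0$ and has integral $1/2$. We set
\[
a=\kappa(\alpha N-K\psi b),\qquad
\sR N=\int_\xi^\infty\zeta^2a''(\zeta)\,d\zeta-\big(\Pi(\varrho,\sq)-\Pi(\rho_*,\rho_*b)\big)N ,
\]
which gives \eqref{profile}. Since $\sq\cdot N=\kappa(\alpha-\xi\alpha')$, we find
\begin{align*}
N\cdot\sR N&=\kappa\int_\xi^\infty(\zeta^2-c_*^2)\,\alpha''(\zeta)\,d\zeta+O(\kappa^2g^2),\\
(\sR N)_{tan}&=-\kappa Kb\int_\xi^\infty\zeta^2\psi''(\zeta)\,d\zeta-\frac{(\sq\cdot N)\,\sq_{tan}}\varrho .
\end{align*}
The first integrand is comparable to $\phi_1+\phi_2$, because $\phi_1$ is supported below the sound speed and $\phi_2$ above it. The second integral is bounded uniformly in $K$, vanishes for $\xi\geq1/K$, and equals $1$ near $\xi=0$. Hence, for $\kappa$ small depending on $K$,
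\[
c\kappa g\leq N\cdot\sR N\leq C\kappa g,\qquad|(\sR N)_{tan}|\leq C\kappa g .
\]
We complete the definition of $\sR$ by taking $C_1\kappa g(\Id-N\otimes N)$ as its tangential block. If $C_1$ is a large constant, then $c\kappa g\Id\leq\sR\leq C\kappa g\Id$. This proves (i). It also proves (ii), since $\int(a-\xi a')=2\int a$.

Finally we expand $E$ at $(\rho_*,\rho_*b)$, where $\partial_qE=b$. As $\int(\varrho-\rho_*)\,d\xi=\kappa\alpha(0)=0$, the inner integral in (iii) is at least $\kappa K|b|^2-C\kappa-C_K\kappa^2$. We choose $K$ large and then $\kappa$ small.
\end{proof}

\subsection{Core of the proof of Theorem \ref{ThDomain}}

We fix $\kappa$ and work in setting (a). For a smooth vector field $F$ let $\mathcal RF=\nabla w+(\nabla w)^T$, where $w$ solves $\div(\nabla w+(\nabla w)^T)=-F$ with $w=0$ on $\partial\Omega$. By elliptic regularity $\mathcal RF$ is smooth, and
\begin{equation}
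\label{inverse}
\div\mathcal RF=-F,\qquad\|\mathcal RF\|_{L^\infty}\leq C\|F\|_{L^4}.
\end{equation}
We also use that, near the boundary, the divergence of a matrix field $M$ is the sum of $\partial_d(MN)$ and of tangential derivatives of $M$.

\medskip\noindent
\emph{Step 1: the inviscid problem.} Let $t_0>0$ and $s=t+t_0$. In this step the estimates refer to $s\to0$ and are uniform in $0\leq t\leq s$. Let $y$ be the projection of $x$ on $\partial\Omega$ and $\xi=d/s$. We set
\[
\rho^0=\rho^E-\div\big(s\,a(y,\xi)\big),\qquad q^0=\rho^Eu^E+\partial_t\big(s\,a(y,\xi)\big).
\]
This pair satisfies the continuity equation, $q^0\cdot n=0$ on $\partial\Omega$, and $\rho^0>0$ for small $s$. In the layer, $\rho^0$ and $q^0$ are smooth functions of $(t,s,y,\xi)$ up to $t=s=0$, where they reduce to $\varrho$ and $\sq$. Consider the residual
\[
F=\partial_tq^0+\div\big(\Pi(\rho^0,q^0)+\sR(y,\xi)\big).
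\]
It vanishes for $\xi\geq\xi_*$. The product $sF$ is also smooth in $(t,s,y,\xi)$, and by \eqref{profile} it vanishes at $t=s=0$. So $F$ and its tangential derivatives are bounded.

Let $v=\int_d^{\infty}F$, the integral being taken along the normal across the layer, and let
\[
R^1=v\otimes N+N\otimes v-(v\cdot N)N\otimes N .
\]
Then $R^1N=v$ and $|R^1|\leq Cs(\xi_*-\xi)_+$. The field $F+\div R^1$ is $O(s)$ and supported in $\overline{\Gamma_{\xi_*s}}$, so by \eqref{inverse} the matrix $R^2=\mathcal R(F+\div R^1)$ is $O(s^{5/4})$. Since $\sR$ is positive definite for $\xi<\xi_*$, we obtain
\[
\sR+R^1+R^2\geq-o(s)\Id .
\]
The energy $\E^E$ of the Euler flow is constant, and (iii) gives
\[
\int_\Omega\Big(E(\rho^0,q^0)+\frac12\tr(\sR+R^1+R^2)\Big)dx=\E^E-\Lambda s+o(s).
\]
We set $R^0=\sR+R^1+R^2+c^0(t)\Id$, and we choose $c^0(t)$ so that $\int(E(\rho^0,q^0)+\frac12\tr R^0)=\E^E$. Then $c^0=2\Lambda s/(3|\Omega|)+o(s)$. Hence there are $T,c>0$ such that, for $t\in[0,T]$ and $t_0\in(0,T]$,
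\begin{equation}
\label{inviscid}
\partial_tq^0+\div\big(\Pi(\rho^0,q^0)+R^0\big)=0,\qquad R^0\geq cs\Id .
\end{equation}
Moreover, as $t_0\to0$, the triple $(\rho^0,q^0,R^0)$ at time $t=0$ remains bounded and converges in $L^1$ to $(\rho^E,\rho^Eu^E,0)$ at that time.

\medskip\noindent
\emph{Step 2: the viscous problem.} We fix $t_0$ and let $\eps\to0$. We use Kato's corrector \cite{Kato} in the form
\[
z=\curl\big(\sqrt\eps\,f(d/\sqrt\eps)\;q^0\times N\big),\qquad f\in C_c^\infty([0,1)),\quad f(0)=0,\quad f'(0)=1 .
\]
It is divergence free and equal to $q^0$ on $\partial\Omega$. Let $\bar\rho=\rho^0$ and $\bar q=\bar\rho\bar u=q^0-z$. In $\Gamma_{\sqrt\eps}$ the field $z$ is bounded together with its time derivative and its tangential derivatives, and
\[
|\nabla z|\leq C\eps^{-1/2},\qquad|q^0\cdot N|+|z\cdot N|\leq C\eps^{1/2},\qquad|\partial_d(z\cdot N)|\leq C .
\]
Therefore $F'=-\partial_tz+\div(\Pi(\rho^0,\bar q)-\Pi(\rho^0,q^0))$ is bounded and supported in that strip. Also $\eps\|\nabla\bar u\|_{L^\infty}+\eps\|\nabla\bar u\|_{L^2}^2=O(\sqrt\eps)$. We set
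\[
\bar R=R^0+\eps\bS(\nabla\bar u)+\mathcal RF'+c^1(t)\Id ,
\]
where $c^1$ is chosen so that $\fe=\E^E$ at all times. By \eqref{inverse}, $\bar R-R^0\to0$ uniformly. By \eqref{inviscid}, $(\bar\rho,\bar u,\bar R)$ is then a subsolution for small $\eps$.

We now let $t_0=t_0(\eps)$ tend to zero slowly enough that $\|\bar R-R^0\|_{L^\infty}$, $\sup_t\|z\|_{L^2}$ and $\eps\int_0^T\|\nabla\bar u\|_{L^2}^2$ still tend to zero. We apply Theorem \ref{ThFlex} with $\delta=\delta(\eps)$ small enough. By \eqref{close} and \eqref{transfer} with $U=u^E$, both $\mathcal D_\eps(0)$ and the dissipation tend to zero. Finally \eqref{separation} follows from \eqref{transfer} and from the lower bound in \eqref{inviscid}. \qed

\section{Proof of Theorem \ref{ThChannel}}

We apply Proposition \ref{PropLayer} with $\rho_*=1$ and $b=Ae_1$, and we set $\tau=\kappa KA$. Then $\Lambda\geq\tau A$. Near $\xi=0$ we have $\varrho=\rho_1$ and $\sq=\rho_1u_1e_1$, with $u_1=A+O(\kappa)$. We take $\kappa$ so small that $\tau/\beta\leq A/8$ and $u_1\geq A/2$.

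Let $s=t+\eps^{1/4}$ and $T=1/(8\xi_*)$. The flow being plane, the triple $(\varrho,\sq,\sR)(d/s)$ solves the continuity equation and the equation in \eqref{inviscid} exactly. Its velocity $u^0$ satisfies $|\nabla u^0|\leq C\eps^{-1/4}$. Hence, for small $\eps$, the matrix
\[
R^0=\sR(d/s)+\eps\bS(\nabla u^0)+\eps^{1/2}\Id
\]
is positive definite, and with it the viscous momentum equation of Definition \ref{DefSub} holds. In a strip of width comparable to $\eps^{1/4}$ along each wall, the state is a constant $(\rho_1,u_1e_1,R^*)$ with $(R^*N)_{tan}=-\tau e_1$.

In this strip we transfer the stress to the viscosity and to the pressure. Let $G:[0,\infty)\to[0,1]$ be smooth and compactly supported, equal to $1$ exactly on an interval $[0,c_0]$, and such that
\[
\frac\tau\mu\int_0^\infty G=u_1-\frac\tau\beta,\qquad\frac\tau\mu\int_0^\infty G^2\leq\frac A8 .
\]
A short plateau followed by a long and low tail will do. With $G=G(d/\eps)$, we replace the constant state by the steady state defined by
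\[
p(\bar\rho)=p(\rho_1)+G\,R^*_{33},\qquad
\bar u=\Big(u_1-\frac\tau\mu\int_{d/\eps}^\infty G\Big)e_1,\qquad\bar R=(1-G)R^* .
\]
Elsewhere we keep $(\bar\rho,\bar u,\bar R)=(\varrho,u^0,R^0)$. In the strip the vector $(p(\bar\rho)\Id-\eps\bS(\nabla\bar u)+\bar R)N$ is constant, so the equations still hold. In $\Gamma_{c_0\eps}$ we have $\bar R=0$ and $\bar u$ is the Couette flow of the statement, which satisfies the boundary condition. We are thus in setting (b), with $d_0=c_0\eps$.

It remains to make $\fe$ constant. The two wall layers are steady. Together with the friction they dissipate at the rate
\[
2\Big(\frac{\tau^2}\mu\int_0^\infty G^2+\frac{\tau^2}\beta\Big)\leq\frac{\tau A}2 .
\]
The rest of the flow dissipates at a rate $O(\eps/s)$. As $\int_\Omega\tr\bS(\nabla u^0)=0$, it follows that
\[
\frac{d\fe}{dt}\leq-\Lambda+\frac{\tau A}2+O(\eps^{3/4})<0 .
\]
So we obtain a subsolution by adding to $\bar R$ a suitable term $c(t)D$, with $c\geq0$ and $c(0)=0$.

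At time zero this subsolution is bounded and converges in $L^1$ to $(1,Ae_1,0)$ as $\eps\to0$. At time $t$ we have $\int\bar\rho\bar u\cdot e_1\to A-2\tau t$ by (ii), and $\liminf\int\tr\bar R\geq2t\int_0^\infty\tr\sR\,d\xi$. We conclude with Theorem \ref{ThFlex} and \eqref{transfer}, taking $\delta=\delta(\eps)$ small enough. \qed

\section{Proof of Theorem \ref{ThFlex}}

\subsection{The iteration}

\begin{Proposition}
\label{PropStep}
Let $1<\gamma<17/16$ and $\delta>0$, and let $(\rho,u,R)$ be a subsolution. There is a subsolution $(\rho',u',R')$ with the same value of $\fe$, such that $(\rho',u')=(\rho,u)$ outside a compact subset of $\cO$, $\rho'\geq\rho-\delta$ and, at all times,
\begin{gather}
\label{step1}
\|R'\|_{L^1}+\|\rho'-\rho\|_{L^\gamma}+\|\rho'u'-\rho u\|_{L^1}+\|u'-u\|_{H^1}\leq\delta,\\
\label{step2}
\|\sqrt{\rho'}\,u'-\sqrt\rho\,u\|_{L^2}^2\leq2\int_\Omega\tr R\,dx+\delta .
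\end{gather}
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{ThFlex}]
We may assume that $\delta<\inf\bar\rho$. Starting from $(\bar\rho,\bar u,\bar R)$, we apply the proposition repeatedly with the tolerances $4^{-i}\delta$, $i\geq1$. We obtain subsolutions $(\rho_i,u_i,R_i)$ with densities bounded below, and $R_i\to0$ in $C([0,T];L^1)$. By \eqref{step1} and \eqref{step2}, the sequences $\rho_i$, $u_i$ and $\sqrt{\rho_i}\,u_i$ are Cauchy in $C([0,T];L^\gamma)$, $C([0,T];H^1)$ and $C([0,T];L^2)$. Let $\rho$ and $u$ be the first two limits. The third one is $\sqrt\rho\,u$, by convergence in measure.

These strong convergences allow us to pass to the limit in every term of the weak formulations and of $\fe$. They also allow it in the identity
\[
\partial_tB(\rho_i)+\div(B(\rho_i)u_i)+\big(\rho_iB'(\rho_i)-B(\rho_i)\big)\div u_i=0,
\]
for every $B\in C^1([0,\infty))$ with $B'$ compactly supported. In setting (b) all the iterates coincide near the walls, where $R_i=0$, so the Navier condition is preserved as well.
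\end{proof}

We now prove Proposition \ref{PropStep}. Choose $\chi\in C_c^\infty(\cO;[0,1])$ with $\|(1-\chi)R\|_{L^1}\leq\delta/8$ at all times, and a compact set $\cK\subset\cO$ containing a neighbourhood of $\supp\chi$. Choose $\sigma>0$ such that $R\geq2\sigma\Id$ on $\cK\cup\supp D$ and $\|\sigma\Id\|_{L^1}\leq\delta/8$. The stress which we are going to remove is $\tilde R=\chi(R-\sigma\Id)$. We have
\begin{equation}
\label{margin}
R-\tilde R\geq\sigma\Id\ \text{ on }\cK\cup\supp D,\qquad\|R-\tilde R\|_{L^1}\leq\delta/4 .
\end{equation}
Let $\delta'>0$ be small compared with $\sigma$ and $\delta$, in a way which depends only on $\Omega$ and $D$.

Since $2(\gamma-1)<1/8$, we can fix $\lambda,\omega\in(0,1)$ such that
\begin{equation}
\label{exponents}
2\gamma(1+\omega)+\omega<2+\lambda,\qquad\lambda(4+2\omega)+\omega<\frac12 .
\end{equation}
In particular $\omega<\lambda<1/8$. The small parameter is the radius $r$ of the pellets. We set
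\[
\ell=r^\lambda,\qquad V=r^{\omega-1/2},\qquad k=2\lceil\ell^{-1-\omega}\rceil,\qquad P=2\pi k^2 .
\]
As $r\to0$ we have $k\ell\to\infty$, and the second inequality in \eqref{exponents} gives
\begin{equation}
\label{fast}
\frac P{V\ell^2}+\frac1{V\ell^4}\to0 .
\end{equation}
Let $\phi$ be the radial mollifier proportional to $\exp(-1/(1-|x|^2))$ in the unit ball, and $\phi_h=h^{-3}\phi(\cdot/h)$. Note that $|\nabla\phi|\leq C\phi^{1-\omega/6}$.

\subsection{The trajectories of the pellets}

Each pellet runs around a thin solid ring, drifting slowly across its section so as to fill it. For $\varsigma\in(0,1/2)$ let $Q=[-\varsigma,\varsigma]^2$ and
\[
\Xi(\theta,z)=\big((1+z_1)\cos\theta,\ (1+z_1)\sin\theta,\ z_2\big),\qquad(\theta,z)\in(\R/2\pi\mathbb Z)\times Q .
\]
Let $S$ be the density of the image under $\Xi$ of the matrix-valued measure $\partial_\theta\Xi\otimes\partial_\theta\Xi\,d\theta\,dz/(2\pi|Q|)$. It is Lipschitz on the ring and zero outside, and $\tr\int S=1+O(\varsigma)$.

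We cut $Q$ into $k^2$ equal squares. As $k$ is even, they can be ordered cyclically so that consecutive squares are adjacent. Consider the $P$-periodic step function which equals the centre of the $i$-th square for $2\pi(i-1)\leq\theta<2\pi i$. Let $\zeta$ be its mollification at unit scale, and $Z(\theta)=\Xi(\theta,\zeta(\theta))$. Then $Z$, $Z'$ and $Z''$ are bounded, and
\begin{equation}
\label{turn}
(Z,Z')(\theta)=(\Xi,\partial_\theta\Xi)(\theta,z)+O(1/k)
\end{equation}
during the $i$-th turn, for every $z$ in the $i$-th square.

Let $L$ be the inverse of a large integer, and let $M=(R-\sigma\Id)^{1/2}$, which is smooth and invertible on $\cK$. The pellets are indexed by the pairs $j=(y,O)$, where $y\in L^2\mathbb Z^3$ satisfies $\chi(y)>0$ and $O$ is one of the $48$ signed permutation matrices. These matrices satisfy
\begin{equation}
\label{group}
\frac1{16}\sum_OOBO^T=(\tr B)\Id\qquad\text{for every symmetric }B .
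\end{equation}
The mass and the position of pellet $j$ are
\[
m_j=\frac{L^4\chi(y)}{16V^2},\qquad X_j(t,\theta)=y+y_j+LM(t,y)\,O\,Z(\theta),
\]
where $y_j$ is a constant offset with $|y_j|\leq1/k$. The phase will be $\theta=Vt$, and accordingly a dot stands for $\partial_t+V\partial_\theta$. We denote by $\langle\cdot\rangle$ the mean value in $\theta$ at fixed $t$.

\begin{Lemma}
\label{LemPaths}
We can fix $\varsigma$ and $L$ such that, for all small $r$ and suitable offsets, the following properties hold for all $t\in[0,T]$, all $\theta$ and all $x$.
\begin{itemize}
\item[(i)] The balls $B(X_j,4\ell)$ lie in $\cK$, and $|\dot X_j|\leq CV$, $|\ddot X_j|\leq CV^2$.
\item[(ii)] $\big\langle\mathbf 1_{|x-X_j|\leq4\ell}\big\rangle\leq C\ell^3$.
\item[(iii)] $\big|\sum_j\big\langle m_j\dot X_j\otimes\dot X_j\,\phi_\ell(x-X_j)\big\rangle-\tilde R(t,x)\big|\leq\delta'$.
\item[(iv)] $\big|\sum_jm_j|\dot X_j|^2-\int_\Omega\tr\tilde R(t)\,dx\big|\leq\delta'$.
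\item[(v)] $|X_i(t,Vt)-X_j(t,Vt)|>2r$ for $i\neq j$.
\end{itemize}
Here $C$ and the number of pellets do not depend on $r$.
\end{Lemma}

\begin{proof}
Property (i) is clear for small $L$. We average \eqref{turn} over $z$ in the $i$-th square, and then over $i$. Up to displacements $O(1/k)=o(\ell)$, the mean in $\theta$ becomes the mean in $(\theta,z)$. Since $\Xi$ is a diffeomorphism onto the ring, this gives (ii).

Because $|\nabla\phi_\ell|\leq C\ell^{-4}$, it also shows that the sum in (iii) is $\phi_\ell*S_L+O(1/(k\ell))+O(1/V)$, where
\[
S_L(t,x)=\frac1{16}\sum_{y,O}\frac{L^3\chi(y)}{\det M_y}\,M_yO\;S\Big(O^TM_y^{-1}\frac{x-y}L\Big)\,O^TM_y,\qquad M_y=M(t,y).
\]
Only the points $y$ with $|x-y|\leq CL$ contribute, and for them $M_y=M_x+O(L)$ and $\chi(y)=\chi(x)+O(L)$. The argument of $S$ is thus within $O(L)$ of the point $O^TM_x^{-1}(x-y)/L$. These points form a translated lattice of mesh $O(L)$ and covolume $L^3/\det M_x$. So the sum over $y$ is a Riemann sum for $\int S$. By \eqref{group}, as $L\to0$ with $\varsigma$ fixed,
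\[
S_L\to\Big(\tr\int S\Big)\chi M^2=(1+O(\varsigma))\,\tilde R\qquad\text{uniformly}.
\]
Similarly \eqref{group} gives
\[
\sum_jm_j|\dot X_j|^2=|Z'(\theta)|^2\sum_yL^6\tr\tilde R(t,y)+O(1/V),
\]
where $|Z'|^2=1+O(\varsigma)+O(1/k)$. We obtain (iii) and (iv) by choosing $\varsigma$, then $L$, then $r$. All this is uniform in the offsets.

We choose the offsets one after the other. Given the previous ones, the values of $y_j$ which violate (v) lie within $2r$ of a bounded number of curves of length $O(V)$. They fill a volume $O(Vr^2)=o(k^{-3})$, so an admissible value exists.
\end{proof}

From now on $\varsigma$ and $L$ are fixed. The symbols $C$, $O(\cdot)$ and $o(1)$ refer to $r\to0$ and are uniform in time.

\subsection{A cage for the pellets}

The next lemma provides two matrix fields. The first one spreads a force from the scale $r$ to the scale $\ell$. The second one is divergence free, and it is large and positive near the pellet. Its negative part lives at the scale $\ell$. Let $\varpi(x)=(r^2+|x|^2)^{1/2}$.

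\begin{Lemma}
\label{LemCage}
\begin{itemize}
\item[(i)] For $f\in\R^3$ there is a smooth symmetric field $\mathsf T[f]$, linear in $f$ and supported in $\overline{B(0,\ell)}$, such that
\[
\div\mathsf T[f]=(\phi_r-\phi_\ell)f,\qquad|\mathsf T[f]|\leq C|f|\varpi^{-2}.
\]
\item[(ii)] There are a smooth symmetric field $\mathsf N$ supported in $B(0,2\ell)$ and a function $h=C\ell^\omega\phi_{4\ell}$ such that
\[
\div\mathsf N=0,\qquad\mathsf N+h\Id\geq\omega^2\ell^{-1}\varpi^{\omega-2}\,\mathbf 1_{B(0,\ell)}\Id,\qquad\|\mathsf N\|_{L^1}\leq C\ell^\omega .
\]
\end{itemize}
\end{Lemma}

\begin{proof}
Let $\Phi$ be a radial solution of $\Delta\Phi=\phi_r-\phi_\ell$, smooth at the origin. By Gauss' formula, $\nabla\Phi$ vanishes for $|x|\geq\ell$ and is $O(\varpi^{-2})$. We take
\[
\mathsf T[f]=f\otimes\nabla\Phi+\nabla\Phi\otimes f-(f\cdot\nabla\Phi)\Id .
\]
For (ii), every field of the form $(\Delta\varphi)\Id-\nabla^2\varphi$ is divergence free. For $\varphi=\varpi^\omega$ it is equal to
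\[
\omega\varpi^{\omega-2}\Big(2\Id-(2-\omega)\frac{|x|^2\Id-x\otimes x}{\varpi^2}\Big)\geq\omega^2\varpi^{\omega-2}\Id .
\]
We define $\mathsf N$ by taking $\varphi=\ell^{-1}\varpi^\omega\chi_0(x/\ell)$, where $\chi_0\in C_c^\infty(B(0,2))$ equals $1$ on $B(0,1)$. For $\ell\leq|x|\leq2\ell$ we have $|\mathsf N|\leq C\ell^{\omega-3}$ and $\phi_{4\ell}\geq\ell^{-3}/C$. The conclusion follows.
\end{proof}

\subsection{Core of the proof of Proposition \ref{PropStep}}

We write $\mathsf T_j$, $\mathsf N_j$, $h_j$ for $\mathsf T[m_j\ddot X_j]$, $\mathsf N$, $h$ evaluated at $x-X_j$, and we set
\[
\vartheta_j=m_j\phi_r(x-X_j),\qquad\vartheta_j^\ell=m_j\phi_\ell(x-X_j).
\]
With $\theta=Vt$, both densities satisfy the continuity equation with velocity $\dot X_j$. Moreover
\begin{equation}
\label{pellet}
\partial_t\big((\vartheta_j-\vartheta_j^\ell)\dot X_j\big)+\div\big((\vartheta_j-\vartheta_j^\ell)\dot X_j\otimes\dot X_j\big)=m_j\ddot X_j(\phi_r-\phi_\ell)(x-X_j)=\div\mathsf T_j .
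\end{equation}

\medskip\noindent
\emph{Step 1: the response of the surrounding gas.} We collect the stresses which live at the scale $\ell$ in
\[
\Sigma(t,\theta,x)=\sum_j\big(\vartheta_j^\ell\,\dot X_j\otimes\dot X_j+h_j\Id\big).
\]
By Lemma \ref{LemPaths} (ii) and (iii),
\begin{equation}
\label{mean}
|\langle\Sigma\rangle-\tilde R|\leq\delta'+O(\ell^\omega),\qquad\big\langle|\nabla_{t,x}^i\Sigma|\big\rangle\leq C_i\ell^{-i}\quad(i\geq0),
\end{equation}
where the derivatives are taken at fixed $\theta$. Let $\mathsf b(t,\theta,x)$ be the solution of $\partial_\theta^2\mathsf b=\Sigma-\langle\Sigma\rangle$ which is $P$-periodic with mean zero. It is supported in $\cK$, and \eqref{mean} gives
\[
|\nabla_{t,x}^i\partial_\theta\mathsf b|\leq C_iP\ell^{-i},\qquad|\nabla_{t,x}^i\mathsf b|\leq C_iP^2\ell^{-i}.
\]
From here on we take $\theta=Vt$ everywhere. Let $\mathsf B(t,x)=V^{-2}\mathsf b(t,Vt,x)$. By \eqref{fast},
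\begin{equation}
\label{corrector}
\partial_t^2\mathsf B=\Sigma-\langle\Sigma\rangle+o(1)\ \text{ in }L^\infty,\qquad
\|\partial_t\mathsf B\|_{C^2_x}+\|\mathsf B\|_{C^3_x}=o(1).
\end{equation}
The modified background flow is
\[
\tilde\rho=\rho-\sum_j\vartheta_j^\ell+\div\div\mathsf B,\qquad
\tilde\rho\tilde u=\rho u-\sum_j\vartheta_j^\ell\dot X_j-\partial_t\div\mathsf B .
\]
It satisfies the continuity equation. Since $\vartheta_j^\ell$ and $\vartheta_j^\ell\dot X_j$ are $O(V^{-1}\ell^{-4})$ in $C^1_x$, we deduce from \eqref{fast} and \eqref{corrector} that
\begin{equation}
\label{background}
\|\tilde\rho-\rho\|_{C^1_x}+\|\tilde u-u\|_{C^1_x}=o(1).
\end{equation}

\medskip\noindent
\emph{Step 2: the new density and velocity.} We set
\[
\rho'=\tilde\rho+\sum_j\vartheta_j,\qquad\rho'u'=\tilde\rho\tilde u+\sum_j\vartheta_j\dot X_j .
\]
This pair is smooth, satisfies \eqref{NS1}, coincides with $(\rho,u)$ outside $\cK$, and $\rho'\geq\rho-o(1)$. The balls $B_j=B(X_j,r)$ are disjoint by Lemma \ref{LemPaths} (v). Outside them $(\rho',u')=(\tilde\rho,\tilde u)$. In $B_j$ we have
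\begin{gather}
u'-\tilde u=\frac{\vartheta_j}{\tilde\rho+\vartheta_j}(\dot X_j-\tilde u),\notag\\
\label{mixture}
\rho'u'\otimes u'=\tilde\rho\tilde u\otimes\tilde u+\vartheta_j\dot X_j\otimes\dot X_j-\frac{\tilde\rho\vartheta_j}{\tilde\rho+\vartheta_j}(\dot X_j-\tilde u)\otimes(\dot X_j-\tilde u),
\end{gather}
and the last term is $O(V^2)$. Now $\vartheta_j\leq CV^{-2}r^{-3}=Cr^{-2-2\omega}\leq Cr^{-3}$. Together with $|\nabla\phi|\leq C\phi^{1-\omega/6}$, this gives $|\nabla\vartheta_j|\leq Cr^{-1-\omega/2}\vartheta_j^{1-\omega/6}$. Hence
\begin{equation}
\label{gradient}
|\nabla(u'-\tilde u)|\leq CVr^{-1-\omega/2}=Cr^{-3/2+\omega/2}\qquad\text{in }B_j .
\end{equation}
It follows that
\[
\|u'-\tilde u\|_{H^1}\leq Cr^{\omega/2},\qquad\|\vartheta_j\|_{L^\gamma}^\gamma\leq Cr^{3-2\gamma(1+\omega)},\qquad\|\vartheta_j\dot X_j\|_{L^1}\leq C/V .
\]
By \eqref{background}, the last three terms of \eqref{step1} are therefore $o(1)$. The trace of \eqref{mixture} and Lemma \ref{LemPaths} (iv) give
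\begin{equation}
\label{kinetic}
\Big|\int_{\bigcup_jB_j}\rho'|u'|^2\,dx-\int_\Omega\tr\tilde R\,dx\Big|\leq\delta'+o(1).
\end{equation}
With \eqref{background} this proves \eqref{step2}.

\medskip\noindent
\emph{Step 3: the new stress.} Let $\mathsf F=\rho u\otimes u+p(\rho)\Id-\eps\bS(\nabla u)$, and define $\tilde{\mathsf F}$ and $\mathsf F'$ in the same way from $(\tilde\rho,\tilde u)$ and $(\rho',u')$. By \eqref{pellet} and $\div\mathsf N_j=0$, the equation $\partial_t(\rho'u')+\div(\mathsf F'+R'')=0$ holds with the symmetric matrix
\[
R''=R+\mathsf F-\mathsf F'+\partial_t^2\mathsf B+\sum_j\Big((\vartheta_j-\vartheta_j^\ell)\dot X_j\otimes\dot X_j-\mathsf T_j+\mathsf N_j\Big).
\]
It is equal to $R$ outside $\cK$. We write
\[
\tilde{\mathsf F}-\mathsf F'+\sum_j\vartheta_j\dot X_j\otimes\dot X_j=\sum_j\mathsf E_j,
\]
where $\mathsf E_j$ is supported in $\overline{B_j}$. By \eqref{background}, $\mathsf F-\tilde{\mathsf F}=o(1)$ in $L^\infty$. Using \eqref{corrector}, we obtain
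\begin{equation}
\label{newstress}
R''=R-\langle\Sigma\rangle+\sum_j\mathsf C_j+o(1)\ \text{ in }L^\infty,\qquad\mathsf C_j=\mathsf N_j+h_j\Id-\mathsf T_j+\mathsf E_j .
\end{equation}

We claim that $\mathsf C_j\geq0$ for small $r$. By \eqref{mixture} and \eqref{gradient},
\[
|\mathsf E_j|\leq C\big(V^2+\vartheta_j^\gamma+r^{-3/2}\big)\leq Cr^{-2\gamma(1+\omega)} .
\]
On $B_j$, Lemma \ref{LemCage} gives $\mathsf N_j+h_j\Id\geq C^{-1}r^{\omega-2-\lambda}\Id$. This dominates $\mathsf E_j$, by the first inequality in \eqref{exponents}. Next $m_j|\ddot X_j|\leq C$, so that $|\mathsf T_j|\leq C\varpi^{-2}$ on $B(X_j,\ell)$. This is dominated by $\omega^2\ell^{-1}\varpi^{\omega-2}$, because $\ell^{-1}\varpi^\omega\geq r^{\omega-\lambda}\to\infty$. The claim follows, together with the bound $\|\mathsf C_j\|_{L^1}\leq C\ell^\omega$.

From \eqref{margin}, \eqref{mean} and \eqref{newstress} we conclude that, for small $r$,
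\begin{equation}
\label{final}
R''\geq\frac\sigma2\Id\ \text{ on }\cK\cup\supp D,\qquad\|R''-(R-\tilde R)\|_{L^1}\leq2|\Omega|\delta' .
\end{equation}

\medskip\noindent
\emph{Step 4: the energy.} By \eqref{background}, \eqref{kinetic} and \eqref{final}, the gain of kinetic energy compensates the loss in $\frac12\int\tr R$, up to an error $C_0\delta'$ where $C_0$ depends only on $\Omega$. By Step 2, the potential energy and the dissipation change by $o(1)$. The friction term is unchanged. So there is a smooth function $c(t)$, bounded by $\delta'$ times a constant depending only on $\Omega$ and $D$, such that $R'=R''+c(t)D$ restores the value of $\fe$ at all times. By \eqref{margin}, \eqref{final} and the choice of $\delta'$, the matrix $R'$ is positive definite on $\cO\cup\supp D$ and $\|R'\|_{L^1}\leq\delta/2$. This proves Proposition \ref{PropStep}. \qed

\subsection{Proof of Corollary \ref{Cor}}

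Let $v\in C_c^\infty(\Omega)$ be divergence free and nonzero. Let $f$ be a smooth nonzero function on $[0,T]$ which vanishes on $[0,T/2]$. With $\mathcal R$ as in \eqref{inverse}, we set
\[
\bar\rho=1,\qquad\bar u=f(t)v,\qquad\bar R=f'\mathcal Rv-f^2v\otimes v+\eps f\,\bS(\nabla v)+c(t)\Id .
\]
We choose $c(0)$ large, and $c(t)$ so that $\fe$ is constant. This is a subsolution. The pair $(\bar\rho,\bar u)$ does not solve \eqref{NS2}, since a smooth solution which starts at rest with constant density remains at rest, by the energy identity. Letting $\delta\to0$ in Theorem \ref{ThFlex} gives (i).

The triple $(1,0,c(0)\Id)$ is a second subsolution, and it agrees with the first one on $[0,T/2]$. In the proof of Proposition \ref{PropStep}, the cut-off $\chi$, the set $\cK$, the parameters and the offsets can be chosen so as to suit two subsolutions at once. With these choices made, the output on $[0,T/2]$ depends only on the input on $[0,T/2]$. Running the two iterations together, we obtain two conservative solutions which agree on $[0,T/2]$. For small $\delta$ they are distinct, by \eqref{close}. This proves (ii). \qed

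\begin{thebibliography}{99}

\bibitem{AFN} A. Abbatiello, E. Feireisl, A. Novotn\'y. Generalized solutions to models of compressible viscous fluids. \emph{Discrete Contin. Dyn. Syst.} 41 (2021).

\bibitem{BN} C. Bardos, T. T. Nguyen. Remarks on the inviscid limit for the compressible flows. arXiv:1410.4952.

\bibitem{BSW} C. Bardos, L. Sz\'ekelyhidi Jr., E. Wiedemann. Non-uniqueness for the Euler equations: the effect of the boundary. \emph{Russian Math. Surveys} 69 (2014).

\bibitem{BCK} E. Bru\`e, M. Colombo, A. Kumar. Sharp nonuniqueness in the transport equation with Sobolev velocity field. Preprint, 2024.

\bibitem{BV} T. Buckmaster, V. Vicol. Nonuniqueness of weak solutions to the Navier-Stokes equation. \emph{Ann. of Math.} 189 (2019).

\bibitem{CDK} E. Chiodaroli, C. De Lellis, O. Kreml. Global ill-posedness of the isentropic system of gas dynamics. \emph{Comm. Pure Appl. Math.} 68 (2015).

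\bibitem{DLS} C. De Lellis, L. Sz\'ekelyhidi Jr. On admissibility criteria for weak solutions of the Euler equations. \emph{Arch. Ration. Mech. Anal.} 195 (2010).

\bibitem{FJN} E. Feireisl, B. J. Jin, A. Novotn\'y. Relative entropies, suitable weak solutions, and weak-strong uniqueness for the compressible Navier-Stokes system. \emph{J. Math. Fluid Mech.} 14 (2012).

\bibitem{FNP} E. Feireisl, A. Novotn\'y, H. Petzeltov\'a. On the existence of globally defined weak solutions to the Navier-Stokes equations. \emph{J. Math. Fluid Mech.} 3 (2001).

\bibitem{Kato} T. Kato. Remarks on zero viscosity limit for nonstationary Navier-Stokes flows with boundary. In \emph{Seminar on nonlinear partial differential equations}, Math. Sci. Res. Inst. Publ. 2, 1984.

\bibitem{LTT} S. Li, T. Tang, Y. Tang. A Kato-type criterion for vanishing viscosity and magnetic diffusivity limits for compressible magnetohydrodynamics. arXiv:2611.14096.

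\bibitem{LQZZ} Y. Li, P. Qu, Z. Zeng, D. Zhang. Non-uniqueness for the hypo-viscous compressible Navier-Stokes equations. Preprint, 2022.

\bibitem{Lions} P.-L. Lions. \emph{Mathematical topics in fluid mechanics, Vol. 2: Compressible models}. Oxford University Press, 1998.

\bibitem{MM} Y. Maekawa, A. Mazzucato. The inviscid limit and boundary layers for Navier-Stokes flows. arXiv:1610.05372.

\bibitem{MS} S. Modena, L. Sz\'ekelyhidi Jr. Non-uniqueness for the transport equation with Sobolev vector fields. \emph{Ann. PDE} 4 (2018).

\bibitem{PW} P. I. Plotnikov, W. Weigant. Steady 3D viscous compressible flows with adiabatic exponent $\gamma\in(1,\infty)$. \emph{J. Math. Pures Appl.} 104 (2015).

\bibitem{SW} J. Schr\"oder, E. Wiedemann. On the vanishing viscosity limit for inhomogeneous incompressible Navier-Stokes equations on bounded domains. arXiv:2507.01642.

\bibitem{Serre} D. Serre. Divergence-free positive symmetric tensors and fluid dynamics. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018).

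\bibitem{Sueur} F. Sueur. On the inviscid limit for the compressible Navier-Stokes system in an impermeable bounded domain. \emph{J. Math. Fluid Mech.} 16 (2014); arXiv:1203.5187.

\bibitem{VY} A. F. Vasseur, J. Yang. Boundary vorticity estimates for Navier-Stokes and application to the inviscid limit. arXiv:2110.02426.

\bibitem{WZ} Y.-G. Wang, S.-Y. Zhu. On the inviscid limit for the compressible Navier-Stokes system with no-slip boundary condition. \emph{Quart. Appl. Math.} 76 (2018).

\end{thebibliography}

\end{document}
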